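# Exotic invertible motivic spectra over algebraically closed fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of characteristic $p>0$, the Picard groups of the stable motivic homotopy category and of Voevodsky's category of integral motives have infinite rank. For each prime power $m$ prime to $p$ we construct an invertible motivic spectrum $\mathbb X_m$, and these are linearly independent. Their motives are trivial rationally, in the étale topology, and modulo numerical equivalence. They come from a torsion summand of the Chow motive of a surface, whose tensor square splits like that of the complex $\mathbb Z/m$.

## 1. Introduction

For a field $\kappa$, the spheres $S^{a,b}$ form a subgroup $\mathbb Z^2$ of $\operatorname{Pic}\mathrm{SH}(\kappa)$ and of $\operatorname{Pic}\mathrm{DM}(\kappa,\mathbb Z)$. The basic question is which other objects are invertible. The main previous results are these.

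- Hu [Hu] proved that certain affine Pfister quadrics give invertible spectra.
- Bachmann [B1, B2] extended this to all smooth affine quadrics in characteristic $\ne2$, with the exponential characteristic inverted. He also constructed "fixed point" functors which detect the Picard group of the category generated by quadrics.
- Bachmann and Vishik [BV] showed that the motive of an affine quadric determines the quadratic form. Vishik [V1] found all relations among these motives.
- Bondarko and Tabuada [BT] computed the Picard groups of several subcategories, by showing that their invertible objects are pure up to shift. Kumallagov [Ku] showed that the Picard group of finite cellular isotropic spectra is $\mathbb Z^2$.

The quadric examples reflect the arithmetic of $\kappa$: they become spheres over $\bar\kappa$. With enlarged coefficient rings, complex multiplication gives well-known invertible Chow motives that are not Tate. In $\mathrm{SH}$, or in $\mathrm{DM}$ with integer coefficients, I know of no earlier invertible object over an algebraically closed field other than the spheres.

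Throughout, $p$ is any prime and $k=\overline{\mathbb F}_p$. For a perfect field $\kappa\supset k$ and a prime $\ell'\ne p$, let
$$\Phi^\kappa_{\ell'}:\mathrm{DM}_{gm}(k,\mathbb Z[1/p])\to K^b(\mathrm{Num}(\kappa,\mathbb F_{\ell'}))$$
be the weight complex [Bo1, Bo2], followed by base change and passage to numerical motives. For $\ell'=2$ these functors restrict to Bachmann's functors on motives of quadrics, since products of anisotropic quadrics are numerically trivial modulo $2$.

**Theorem A.** *For every prime power $m=\ell^n>1$ with $\ell\neq p$ there is an invertible object $\mathbb X_m\in\mathrm{SH}(k)$, with motive $X_m\in \mathrm{DM}(k,\mathbb Z)$, such that:*

1. *For every perfect field $\kappa\supset k$, the classes of the $X_m$ in $\operatorname{Pic}\mathrm{DM}(\kappa,\mathbb Z)$ are linearly independent, even modulo shifts of invertible Chow motives.*
2. *$\mathbb X_m$ becomes the unit after inverting $\ell$, and $X_m$ becomes the unit in $\mathrm{DM}_{\text{ét}}(k,\mathbb Z)$.*
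3. *Every $\Phi^\kappa_{\ell'}$ sends $X_m$ to the unit, although $X_m$ has infinite order in $\operatorname{Pic}\mathrm{DM}(k,\mathbb F_\ell)$.*

So neither the detection theorem of [B1] nor the purity property of [BT] extends to all motives, even over an algebraically closed field.

**Corollary B.** *For every nonempty $\mathbb F_p$-scheme $\mathcal B$, the group $\operatorname{Pic}\mathrm{SH}(\mathcal B)$ contains a free abelian group of infinite rank which injects into $\operatorname{Pic}\mathrm{DM}(\kappa,\mathbb Z)$ at every geometric point $\operatorname{Spec}\kappa\to\mathcal B$.*

The proof uses supersingular elliptic curves and Artin–Schreier covers. It does not decide whether exotic invertible objects exist over $\mathbb C$, and it does not compute the whole Picard group.

**Outline.** With $\mathbb Z_\ell$-coefficients, a supersingular elliptic curve provides a square root $L$ of the Lefschetz motive. We construct a Chow motive $R$ with homology $\mathbb Z/m$ in degree $0$, and a map $\mathbf 1\to R$ which induces a splitting
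$$R\otimes R\cong R\oplus (R\otimes L).$$
This is the formula $\mathbb Z/m\otimes^{\mathbf L}\mathbb Z/m\cong\mathbb Z/m\oplus\mathbb Z/m[1]$, with $L$ in place of the shift. It makes the fibre of $\mathbf 1\to R$ invertible, much as the splitting of the square of a Rost motive does for Pfister quadrics. The main work is to prove the splitting modulo rational equivalence. We reduce it to a statement about zero-cycles on surfaces built from Fermat curves.

Torsion motives were introduced by Gorchinskiy and Orlov [GO] and studied in [Ka2, V2, SY, HN]. Controlling them on surfaces through the Merkurjev–Suslin theorem is an idea from this literature. The passage to Fermat curves in Section 5 is the geometric form of the classical relation between Gauss and Jacobi sums.

## 2. Preliminaries

Until Section 7 we fix $m=\ell^n$. The letter $K$ denotes the perfect closure of a finitely generated extension of $k$. Chow groups are tensored with $\mathbb Z_\ell$, without completion, so purely inseparable extensions do not change them.

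Chow motives are covariant and are viewed in $\mathrm{DM}(K,\mathbb Z_\ell)$. Put $M\{d\}=M(d)[2d]$ and $CH_0(M)=\operatorname{Hom}(\mathbf 1,M)$. A Chow motive $M$ has *dimension $\le d$* if $M$ and $M^\vee\{d\}$ are effective. It is *torsion* if it vanishes rationally, or equivalently if a power of $\ell$ kills it.

Write $rM\in D^b(\mathbb Z_\ell)$ for the $\ell$-adic homology complex over $\bar K$, and $H_i(M)$ for its homology. We fix a generator of $\mathbb Z_\ell(1)$.

"Krull–Schmidt" refers to two facts. An object with local endomorphism ring that is a retract of $M\oplus N$ is a retract of $M$ or of $N$. A summand of a finite sum of such objects is isomorphic to a sum of some of them.

We use two standard results on étale motives; see [MVW, CD] for the framework.

**(E1)** For smooth $W/K$, the map
$$CH^d(W)\to \operatorname{Hom}_{\text{ét}}(M(W),\mathbf 1\{d\})=H^{2d}_{\text{ét}}(W,\mathbb Z(d))\otimes\mathbb Z_\ell$$
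is bijective for $d=1$ (Hilbert 90) and injective for $d=2$ (Merkurjev–Suslin; see [Ka1]).

**(E2)** With $\mathbb Z/\ell^a$-coefficients, $\mathrm{DM}_{\text{ét}}(K)$ is the derived category of Galois modules. With rational coefficients it equals $\mathrm{DM}(K)$.

By (E2), a geometric motive which has zero homology and vanishes rationally is zero in $\mathrm{DM}_{\text{ét}}(K,\mathbb Z_\ell)$. Also, if $M,N$ are geometric motives over $k$ and $\ell^a$ kills $N$, then
$$\operatorname{Hom}_{\text{ét}}(M,N)=\operatorname{Hom}(rM,rN),\tag{2.1}$$
because $N$ is a retract of $N/\ell^a$.

**Lemma 2.1.** *Let $M,N$ be Chow motives over $K$.*

*(a) If $M\otimes N^\vee\{d\}$ is effective, then $\operatorname{Hom}(M,N)\to\operatorname{Hom}_{\text{ét}}(M,N)$ is bijective for $d=1$ and injective for $d=2$.*

*(b) A torsion motive of dimension $\le2$ with zero homology is zero.*

*(c) Let $K=k$, and let $N$ be torsion of dimension $\le2$. Then $\operatorname{End}(N)$ is finite. If $H_i(N)=0$ for $i\ne1$ and $M$ is effective, then a morphism $M\to N$ is determined by its effect on $H_1$.*

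*Proof.* Part (a) follows from (E1) and $\operatorname{Hom}(M,N)=\operatorname{Hom}(M\otimes N^\vee\{d\},\mathbf 1\{d\})$. For (b), apply (a) and (E2) to the identity morphism. Part (c) follows from (a) and (2.1), since $H_0(M)$ is free. ∎

The next lemma is the argument of Bloch and Srinivas [BS].

**Lemma 2.2.** *Let $f:N\to M$ be a morphism of effective Chow motives over $k$ which is surjective on $CH_0$ over every $K$. Then there is $s:M\to N$ such that $1-fs$ factors through $M'\{1\}$ with $M'$ effective. In particular, if $CH_0(M_K)=0$ for all $K$, then $M\{-1\}$ is effective.*

*Proof.* Write $M$ as a summand of $M(W)$, with projection $\pi$. Spreading out zero-cycles gives $s_0:M(W)\to N$ such that $\pi-fs_0$ vanishes at the generic points of $W$. This difference is then represented by a cycle each of whose components lies over a subvariety $Z\subset W$ of some codimension $c\ge1$.

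By Gabber's theorem [IT], $Z$ has a smooth projective alteration $Z'$ of degree prime to $\ell$. Up to that degree the component lifts to $Z'$, so it factors through the Gysin map $M(W)\to M(Z')\{c\}$. Take $s=s_0|_M$. The last assertion is the case $N=0$. ∎

**Lemma 2.3.** *Let $D/K$ be a smooth projective geometrically connected curve. If $\epsilon\in\operatorname{End}M(D)$ induces an idempotent on $H_*(D)/\ell$, then some idempotent of $\mathbb Z_\ell[\epsilon]$ induces the same map.*

*Proof.* Hensel's lemma gives such an idempotent in the image of $\mathbb Z_\ell[\epsilon]$ in $\operatorname{End}H_*(D)$. It lifts because the homologically trivial endomorphisms of $M(D)$ form a nilpotent ideal. Indeed, $\operatorname{Pic}(D\times D)$ injects into its analogue over $\bar K$. Over $\bar K$ these endomorphisms are strictly triangular for the decomposition $\mathbf 1\oplus h_1(D)\oplus\mathbf 1\{1\}$. ∎

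Fix a supersingular elliptic curve $E/k$. For curves $E',E''$ isogenous to $E$ we have
$$\operatorname{Hom}(h_1E',h_1E'')=\operatorname{Hom}(E',E'')\otimes\mathbb Z_\ell=\operatorname{Hom}(T_\ell E',T_\ell E'').\tag{2.2}$$
Let $L\subset h_1(E)$ be the image of a rank one idempotent. Its homology is $\mathbb Z_\ell$ in degree $1$. By (2.2), $h_1(E')\cong L\oplus L$, and every rank one summand of $T_\ell E'$ is the homology of a summand isomorphic to $L$. We write $L^i$ for tensor powers.

**Lemma 2.4.** *We have $L^2\cong\mathbf 1\{1\}$, so $L$ is invertible. Over any $K$, the group $\operatorname{Hom}(L^i,L^j)$ is $\mathbb Z_\ell$ if $j=i$, and zero if $j<i$ or $j\ge i+2$.*

*Proof.* Self-duality of $h_1(E)$ gives $L^\vee\{1\}\cong L$. The composite $\mathbf 1\to L\otimes L^\vee\to\mathbf 1$ is the Euler characteristic $-1$. Hence $L^2\cong\mathbf 1\{1\}\oplus Z$, where $Z$ has zero homology.

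As a summand of $M(E\times E)$, the motive $Z$ is rationally finite-dimensional, so it vanishes rationally [Ki]. By Lemma 2.1(b), $Z=0$.

For $a>0$ we have $\operatorname{Hom}(L^a,\mathbf 1)=0$, since $L^a$ is effective with $H_0=0$. For $a\ge2$ we have $CH_0(L^a)=CH_0(L^{a-2}\{1\})=0$. ∎

## 3. A Chow motive with homology $\mathbb Z/m$

Let $G=\mathbb Z/m$, and fix an identification $E[m]=G^2$. By (2.2) there are $\alpha_1,\alpha_2,\beta\in\operatorname{End}(E)$ acting on $E[m]$ by
$$\alpha_1(g_1,g_2)=(g_1,0),\qquad \alpha_2(g_1,g_2)=(g_2,0),\qquad \beta(g_1,g_2)=(0,g_1).$$

Let $C$ be the smooth projective curve
$$z^p-z=x^m.$$
The group $G$ acts by $x\mapsto\zeta^gx$, where $\zeta$ is a primitive $m$-th root of unity. The group $\Gamma=\mathbb F_p$ acts by translating $z$. Both quotients are $\mathbb P^1$. The fixed points of $G$ are the points $c_j$ over $z=j$, for $j\in\mathbb F_p\cup\{\infty\}$.

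Define a smooth projective surface by the free action
$$S=(E\times C)/G,\qquad g\cdot(e,c)=(e+(g,0),\,gc).$$
Let $\bar E=E/(G\times0)$. The projection $b:S\to\bar E$ has fibre $C$, and each $c_j$ gives a section $\bar E_j\subset S$. The fibre of $z:S\to\mathbb P^1$ over $j\in\mathbb F_p\cup\{\infty\}$ is $m\bar E_j$. The groups $E$ and $\Gamma$ act on $S$, and the actions commute.

Let $\Lambda$ be the ring of integers of $\mathbb Q_\ell(\mu_p)$, and let $\psi:\Gamma\to\Lambda^\times$ be a nontrivial character.

**Proposition 3.1.** *There are a summand $P$ of $M(S)$ and a morphism $i:L\to P$ with the following properties.*

*(a) $P$ is torsion, $rP\cong\mathbb Z/m[1]$, and $\operatorname{End}(P)=\mathbb Z/m$.*

*(b) $i$ is surjective on $H_1$.*

*(c) $P^\vee\{2\}\cong L\otimes P$.*

*(d) With coefficients in $\Lambda$, there is a split epimorphism $\pi:M(S)\to P$ with $\pi\gamma=\psi(\gamma)\pi$ for all $\gamma\in\Gamma$.*

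*(e) The summand $P\subset M(S)$, and a summand $L\subset M(\bar E)$, are cut out by $\mathbb Z_\ell$-linear combinations of graphs of morphisms. The map $i$ is the composite $L\to M(\bar E_0)\to M(S)\to P$.*

*Proof.* **Step 1: the torsion part.** Let $T\subset M(S)$ be the image of $1-\frac1p\sum_{\gamma\in\Gamma}\gamma$. This projector equals its transpose, so $T^\vee\{2\}\cong T$.

Translations by torsion points act trivially on the rational motive of $E$. Hence rationally $M(S)\cong M(E)\otimes M(C/G)$, on which $\Gamma$ acts trivially. So $T$ is torsion. Its homology lies in degrees $1$ and $2$, since the other homology groups of a surface are free.

Since $b$ has a section, the Leray sequence with $\mathbb Z/\ell^a$-coefficients gives
$$0\to H^1(\bar E)\to H^1(S)\to H^1(C)^G\to0.$$
The group $\Gamma$ acts trivially on the left term and without invariants on the right term. Thus $H_1(C)\to H_1(T)$ is onto, and $H_1(T)$ is dual to the $\ell$-primary part of $\operatorname{Pic}^0(C)^G$.

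By Hilbert 90 and $H^2(G,k^\times)=0$, every invariant divisor class contains an invariant divisor. So $\operatorname{Pic}^0(C)^G$ is generated by the classes $d_j=c_j-c_\infty$, for $j\in\mathbb F_p$. An invariant principal divisor is the divisor of a function $x^ah(z)$. The relations are therefore $md_j=0$ and $\sum d_j=0$, and
$$\operatorname{Pic}^0(C)^G=(\mathbb Z/m)^{\mathbb F_p}/\text{diagonal}.\tag{3.1}$$
In particular $H_1(T)$ is free of rank $p-1$ over $\mathbb Z/m$.

**Step 2: separating the two degrees.** The map $\phi(e,c)=(\alpha_1e,c)$ is a finite endomorphism of $S$ commuting with $\Gamma$. Its degree is divisible by $\ell$.

It is the identity on the fibre $b^{-1}(0)$, hence on $H_1(T)$. So $\phi^*=1$ on $H^2(T,\mathbb Z_\ell)=\operatorname{Ext}^1(H_1T,\mathbb Z_\ell)$. By Poincaré duality and the projection formula, $\phi_*=\deg\phi$ on $H_2(T)$, which is nilpotent.

Since $\operatorname{End}(T)$ is finite, some power of $\phi|_T$ is idempotent. Its image $T_1$ has homology $H_1(T)$, concentrated in degree $1$.

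By Lemma 2.1(c), $\operatorname{End}(T_1)$ injects into $\operatorname{End}(H_1T)$. We claim that this map is onto. The automorphisms $(x,z)\mapsto(c^{1/m}x,\,cz+j)$, for $c\in\mathbb F_p^\times$ and $j\in\mathbb F_p$, act on $S$ and preserve $T_1$. Over $\Lambda$, the module (3.1) is a sum of rank one $\Gamma$-eigenspaces, one for each nontrivial character. The group ring of $\Gamma$ supplies the projections onto them, and $\mathbb F_p^\times$ permutes them transitively. So these automorphisms span all endomorphisms, and
$$\operatorname{End}(T_1)=\operatorname{End}(H_1T)\cong M_{p-1}(\mathbb Z/m).\tag{3.2}$$

The image $P$ of any rank one idempotent satisfies (a), and is cut out by a combination of graphs. Over $\Lambda$, (3.2) shows that $P$ is isomorphic to the $\psi$-eigensummand of $T_1$. This gives (d).

**Step 3: the map $i$.** The functions $z-j$, for $j\in\mathbb F_p$, define Kummer classes $w_j\in H^1(S,\mathbb Z/m)$. Their sum is the class of the cover $E\times C\to S$, whose restriction to $\bar E_0$ has order $m$. For $j\ne0$, the class $w_j$ restricts to zero on $\bar E_0$. So $w_0-w_1$ has order $m$ on $\bar E_0$.

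The $\Gamma$-average of $w_0-w_1$ is zero, so it belongs to $H^1(T,\mathbb Z/m)$. Hence the image of $H_1(\bar E_0)\to H_1(T)$ contains an element of order $m$. We may therefore choose $P$ so that $H_1(\bar E_0)\to H_1(P)$ is onto.

Choose $\delta\in\operatorname{End}(\bar E)$ inducing a projection of $H_1(\bar E)/\ell$ onto a line that surjects onto $H_1(P)/\ell$. Apply Lemma 2.3 to $[\delta]-[0]$. The resulting summand of $M(\bar E)$ has homology $\mathbb Z_\ell$ in degree $1$, so it is isomorphic to $L$ by Krull–Schmidt. This proves (b) and (e).

**Step 4: duality.** The cyclic isogeny $E\to\bar E$ is nonzero on $H_1/\ell$. So we can choose maps $L\to h_1(E)$ and $h_1(\bar E)\to L$ whose composite with this isogeny is $1_L$. Consider
$$L\otimes P\to M(E\times S)\xrightarrow{\ \mathrm{act}\ }M(S)\xrightarrow{(b,1)}M(\bar E\times S)\to L\otimes P.\tag{3.3}$$
This is a scalar in $\mathbb Z/m$, which we compute on $H^2(-,\mathbb Z/m)$.

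Let $\xi\in H^1(\bar E)$ and $w\in H^1(S)$ be pulled back from generators for $L$ and $P$. The class $w$ has zero $\Gamma$-average, so it vanishes on the $E$-orbit $\bar E_\infty$, which $\Gamma$ fixes pointwise. Thus $\mathrm{act}^*w=1\times w$, and
$$\mathrm{act}^*(b^*\xi\cup w)=\xi|_E\times w+1\times(b^*\xi\cup w).$$
The last term vanishes on $L\otimes P$. Hence (3.3) is the identity.

By $\Gamma$-equivariance, $L\otimes P\to M(S)$ lands in $T$. So $L\otimes P$ is a retract of $T$, and by duality so is $(L\otimes P)^\vee\{2\}$. The latter has local endomorphism ring and nonzero $H_1$. The complement of $T_1\cong P^{\oplus(p-1)}$ in $T$ has $H_1=0$. Krull–Schmidt now gives $(L\otimes P)^\vee\{2\}\cong P$, which is (c). ∎

## 4. Zero-cycles on a Fermat quotient

Let $u\in K^\times$, and let $F_u$ be the Fermat curve
$$x_1^m+x_2^m=u\,x_3^m.$$
The group $G^2$ acts on $F_u$ by scaling $x_1$ and $x_2$, and on $E$ by translation. Put
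$$Y=(E_K\times F_u)/G^2.$$
Let $D_a\subset Y$ be the image of $E\times\{x_a=0\}$, for $a=1,2,3$. These are disjoint smooth curves, and the $mD_a$ are fibres of $Y\to F_u/G^2=\mathbb P^1$.

Over $\bar K$ we have $D_a\cong E/G_a$, where $G_1=G\times0$, $G_2=0\times G$, and $G_3$ is the diagonal. The isomorphism $D_3\cong E/G_3$ holds already over $K$.

**Proposition 4.1.** *The map $CH_0(D_1)\oplus CH_0(D_3)\to CH_0(Y)$ is surjective.*

*Proof.* We construct an exact triangle of étale motives around $M(Y)$, and then apply Lemma 2.1(a).

**Step 1: homology of $Y$.** Put $\Pi=T_\ell E$ and $\Pi'=\frac1m\Pi=H_1(E/E[m])$. Choose a basis $h_1,h_2$ of $\Pi'$ lifting the standard basis of $\Pi'/\Pi=G^2$, and put $h_3=h_1+h_2$. Then $H_1(D_a)=\Pi+\mathbb Z_\ell h_a$. We claim:

(i) $H_1(Y)\to\Pi'$ is an isomorphism;

(ii) intersection with $D_2$ maps $H_2(Y)$ onto $\mathbb Z_\ell$.

Over $\bar K$ we may take $u=1$. All the data then lift to characteristic zero, so by smooth proper base change we may compute over $\mathbb C$.

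The curve $F_u\setminus\{x_2=0\}$ is a $G^2$-cover of the affine line branched at two points, with inertia groups $G_1$ and $G_3$. The quotient orbifold has fundamental group $G_1*G_3$. So for $U=Y\setminus D_2$,
$$\pi_1(U)=\pi_1(E/E[m])\times_{G^2}(G_1*G_3).$$
This group is generated by $\pi_1(E)$ and lifts $\gamma_1,\gamma_3$ of the standard generators of $G_1,G_3$. The power $\gamma_a^m$ lies in $\pi_1(E)$ and is congruent to $mh_a$ modulo $m\Pi$. Since $mh_1$ and $mh_3$ generate $\Pi$, the $\mathbb Z_\ell$-module $H_1(U)$ is generated by $\gamma_1$ and $\gamma_3$.

The surjections $H_1(U)\to H_1(Y)\to\Pi'$ are therefore isomorphisms. This gives (i), and (ii) follows from the Gysin sequence
$$H_2(Y)\to H_0(D_2)\to H_1(U)\to H_1(Y).$$

Rationally $M(Y)\cong M(E\times\mathbb P^1)$. By (i) and Poincaré duality, the groups $H_j(Y)$ are free of ranks $1,2,2,2,1$. In particular $[D_1]=[D_2]$ in $H_2(Y)$. This class has square zero and is primitive by (ii). So the sequence
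$$0\to\mathbb Z_\ell[D_1]\to H_2(Y)\xrightarrow{\ \cdot D_2\ }\mathbb Z_\ell\to0\tag{4.1}$$
is exact.

**Step 2: summands of the three curves.** The endomorphism $\beta\alpha_2$ of $E$ acts on $G^2$ by $(g_1,g_2)\mapsto(0,g_2)$. Together with the identity of $\{x_1=0\}$, it defines an endomorphism $\epsilon$ of $D_1$ over $K$.

Modulo $\ell$, this endomorphism is the identity on $H_0(D_1)$ and zero on $H_2(D_1)$. The module $H_1(D_1)$ has basis $h_1,mh_2$, and on $H_1(D_1)/\ell$ the map $\epsilon$ is a projection onto the second basis vector.

Let $A_1\subset M(D_1)$ be the kernel of the idempotent given by Lemma 2.3. Then $H_0(A_1)=0$ and $H_2(A_1)=\mathbb Z_\ell[D_1]$. The module $H_1(A_1)$ is spanned by one vector, congruent to $h_1$ modulo $\ell\Pi'$. Define $A_2\subset M(D_2)$ symmetrically.

Since $D_3$ is a constant supersingular curve, (2.2) gives a summand
$$A_3=\mathbf 1\oplus L\subset M(D_3),\qquad H_1(A_3)=\mathbb Z_\ell h_3.$$
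Put
$$A=A_1\oplus A_3,\qquad A'=A_2\oplus A_3,\qquad B=(A')^\vee\{2\}.$$
The inclusions of the curves give $f:A\to M(Y)$ and $f':A'\to M(Y)$. Let $g:M(Y)\to B$ be the transpose of $f'$.

We have $gf=0$. Components involving two different curves vanish because the curves are disjoint. The remaining component is a map $L^0\oplus L^1\to L^4\oplus L^3$, which is zero by Lemma 2.4.

By (i), both $f$ and $f'$ are isomorphisms on $H_0$ and $H_1$. Together with (4.1) and duality, this shows that
$$0\to H_*(A)\to H_*(Y)\to H_*(B)\to0\tag{4.2}$$
is exact.

**Step 3: an exact triangle of étale motives.** Choose a map $\operatorname{Cone}(f)\to B$ extending $g$. It is an isomorphism on homology by (4.2).

It is also a rational isomorphism. This can be checked over $K(u^{1/m})$, where $A$, $M(Y)$ and $B$ are rationally sums of powers of $L$. By Lemma 2.4, morphisms between such sums are triangular, with diagonal blocks given by their effect on homology. So every graded map on homology is induced by a morphism, and a morphism that is bijective on homology is invertible. Lift a splitting of (4.2) to a rational morphism $\sigma:B\to M(Y)$. Then $g\sigma$ and $(f,\sigma)$ are isomorphisms, so $A\to M(Y)\to B$ is rationally split exact.

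By (E2), $A\to M(Y)\to B$ is therefore part of an exact triangle in $\mathrm{DM}_{\text{ét}}(K,\mathbb Z_\ell)$.

**Step 4: conclusion.** Let $y\in CH_0(Y)$. Since $B\{-1\}$ is effective, $CH_0(B)=0$, so $gy=0$. Hence $y=fa$ in the étale category for some $a\in\operatorname{Hom}_{\text{ét}}(\mathbf 1,A)$. By Lemma 2.1(a) with $d=1$, the class $a$ comes from $CH_0(A)$. By the same lemma with $d=2$, the equality $y=fa$ holds in $CH_0(Y)$. ∎

## 5. The tensor square of $P$

**Proposition 5.1.** *The map $i\otimes1:L\otimes P\to P\otimes P$ is surjective on $CH_0$ over every $K$.*

*Proof.* By faithful flatness we may extend coefficients to $\Lambda$ and use the map $\pi$ of Proposition 3.1(d). Lemma 2.1(c) and Proposition 4.1 persist under this extension. Write $I_K$ for the image of $CH_0((L\otimes P)_K)$.

**Step 1: reduction to a threefold.** Let $V=(E\times C\times C)/G^2$, where $G^2$ acts on $E$ by translation and on $C\times C$ factorwise. There are morphisms
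$$q_a:V\to S,\qquad (e,c^1,c^2)\mapsto(\alpha_ae,c^a)\qquad(a=1,2),$$
$$\rho:S\times S\to V,\qquad ((e_1,c^1),(e_2,c^2))\mapsto(e_1+\beta e_2,c^1,c^2).$$
Put $\theta=(\pi\otimes\pi)\circ(q_1,q_2):M(V)\to P\otimes P$.

We claim that $\pi q_1\rho=\pi\,\mathrm{pr}_1$. By Lemma 2.1(c) it suffices to compare the two maps on $H_1(S\times S)$. Both transform under $\Gamma\times\Gamma$ by the character $\psi\boxtimes1$. The corresponding eigenspace lies in the image of the homology of the curve $c\mapsto((0,c),(0,c_\infty))$. On this curve $q_1\rho=\mathrm{pr}_1$, which proves the claim.

Likewise $\pi q_2\rho=\pi\,\mathrm{pr}_2$. Tensor these two identities and precompose with the diagonal of $S\times S$. The result is $\theta\rho=\pi\otimes\pi$. So $\theta$ is a split epimorphism, and it suffices to show that $\theta(CH_0(V_K))\subset I_K$.

**Step 2: cycles over the multiple fibres.** For $j\in\mathbb F_p\cup\{\infty\}$, the map $H_1(\bar E_j)\to H_1(P)$ induced by $\pi$ lifts through the surjection $H_1(L)\to H_1(P)$. By (2.2), the lift is induced by a morphism $M(\bar E_j)\to L$. By Lemma 2.1(c), $\pi|_{M(\bar E_j)}$ thus factors through $i$.

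Hence $\theta$ maps into $I_K$ every zero-cycle supported on $\bigcup_jq_1^{-1}(\bar E_j)$.

**Step 3: general cycles.** Let $(x_a,z_a)$ be the coordinates on the two copies of $C$. By the moving lemma, $CH_0(V_K)$ is generated by closed points $v$ at which $z_1,z_2$ are finite and $z_1+z_2\notin\mathbb F_p$. Using push-forward from the residue field, we may assume $v\in V(K)$. Put
$$t=(z_1+z_2)(v)\in K,\qquad u=t^p-t\in K^\times.$$
The affine curve $z_1+z_2=t$ in $C_K\times C_K$ has equations
$$x_1^m+x_2^m=u,\qquad z_1^p-z_1=x_1^m.$$
It is smooth. Its smooth completion $C_t$ is a Galois cover of $F_u$ with group $\Gamma$, acting by $(z_1,z_2)\mapsto(z_1+j,z_2-j)$.

The surface $V_t=(E_K\times C_t)/G^2$ therefore has a morphism $\iota:V_t\to V_K$ and a finite flat quotient map $\varpi:V_t\to V_t/\Gamma=Y$. The point $v$ lifts to a point $v'\in V_t(K)$.

The morphism $\theta\iota$ is $\Gamma$-invariant, because $\psi(j)\psi(-j)=1$. Hence
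$$p\,\theta(v)=\theta\iota\Big(\sum_{\gamma\in\Gamma}\gamma v'\Big)=\theta\iota(\varpi^*\varpi_*v').$$
By Proposition 4.1, $\varpi_*v'$ is rationally equivalent to a cycle on $D_1\cup D_3$. The pull-back of that cycle is supported where $x_1\in\{0,\infty\}$, and $q_1\iota$ maps this locus into $\bigcup_j\bar E_j$. By Step 2, $p\,\theta(v)\in I_K$. Since $p$ is a unit, $\theta(v)\in I_K$. ∎

**Theorem 5.2.** *The map $i\otimes1:L\otimes P\to P\otimes P$ is a split monomorphism with cokernel $P\{1\}$.*

*Proof.* Write $f=i\otimes1$. The homology of $P\otimes P$ is $\mathbb Z/m$ in each of the degrees $2$ and $3$, and $f$ is an isomorphism on $H_2$.

By Proposition 5.1 and Lemma 2.2, there is $s$ such that $1-fs$ factors through $M'\{1\}$ with $M'$ effective. The group $H_2(M'\{1\})=H_0(M')$ is free, so $fs=1$ on $H_2(P\otimes P)$. Hence $sf=1$ on $H_2(L\otimes P)$. Since $\operatorname{End}(L\otimes P)=\mathbb Z/m$, we get $sf=1$. Thus
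$$P\otimes P=(L\otimes P)\oplus N,\qquad CH_0(N_K)=0\ \text{ for all }K.$$

By Proposition 3.1(c) and Lemma 2.4,
$$(P\otimes P)^\vee\{3\}\cong P\otimes P,\qquad (L\otimes P)^\vee\{3\}\cong P\{1\}.$$
So $P\{1\}$ is also a retract of $P\otimes P$. Its homology is in degree $3$, so it is not a retract of $L\otimes P$. By Krull–Schmidt, $N=P\{1\}\oplus Z$, where $Z$ is torsion with zero homology.

By Lemma 2.2, $Z\{-1\}$ is effective. So is $(Z\{-1\})^\vee\{2\}=Z^\vee\{3\}$, being a summand of $P\otimes P$. Thus $Z\{-1\}$ has dimension $\le2$, and it vanishes by Lemma 2.1(b). ∎

## 6. The invertible objects

Put
$$R=P\otimes L^{-1},\qquad \eta=i\otimes L^{-1}:\mathbf 1\to R,\qquad X=\operatorname{fib}(\eta).$$
The realization of $\eta$ is a surjection $\mathbb Z_\ell\to\mathbb Z/m$, so $rX\cong\mathbb Z_\ell$.

**Proposition 6.1.** *$X$ is invertible in $\mathrm{DM}(k,\mathbb Z_\ell)$.*

*Proof.* We work in the rigid thick subcategory generated by Chow motives. Theorem 5.2 and Proposition 3.1(c) give
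$$X\otimes R\cong R\otimes L[-1],\qquad R^\vee\cong R\otimes L^{-1}.$$
Dualizing the first formula and using the second gives $X^\vee\otimes R\cong R\otimes L^{-1}[1]$. Hence $X\otimes X^\vee\otimes R\cong R$.

Let $Q$ be the cone of $\mathrm{coev}:\mathbf 1\to X\otimes X^\vee$. The map $\mathrm{coev}\otimes R$ is identified with an element of $\operatorname{End}(R)=\mathbb Z/m$. It is an isomorphism on homology, because $rX$ is invertible. So it is an isomorphism, and $Q\otimes R=0$.

Modulo the thick tensor ideal generated by $R$ we have $X\cong\mathbf 1$, so $Q$ lies in that ideal. Therefore $Q\otimes Q=0$. Since $Q$ is a retract of $Q\otimes Q^\vee\otimes Q$, it is zero. ∎

To lift $X$ to spectra we use Bachmann's conservativity theorem [B2]. Over a perfect field of finite $2$-étale cohomological dimension, consider a connective and slice-connective spectrum on which the exponential characteristic is invertible. The theorem says that it is zero if its motive is zero.

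Write $M_\ell:\mathrm{SH}(k)\to\mathrm{DM}(k,\mathbb Z_\ell)$ for the motive functor.

**Lemma 6.2.** *If $\mathbb W$ is compact in $\mathrm{SH}(k)_{(\ell)}$, then every $g\in\operatorname{End}(\mathbb W)$ with $M_\ell(g)=0$ is nilpotent.*

*Proof.* The telescope $\mathbb W[g^{-1}]$ is $\ell$-local, connective and slice-connective. Its motive is zero, since $\mathbb Z_{(\ell)}\to\mathbb Z_\ell$ is faithfully flat. So the telescope is zero, and compactness makes $g$ nilpotent. ∎

**Proposition 6.3.** *There is a map $\tilde\eta:\mathbf 1\to\tilde R$ in $\mathrm{SH}(k)$ with $M_\ell(\tilde\eta)\cong\eta$, where $\tilde R$ is dualizable and killed by a power of $\ell$. Its fibre $\mathbb X_m$ is invertible in $\mathrm{SH}(k)$.*

*Proof.* Smooth projective varieties are dualizable in $\mathrm{SH}(k)$ [Ri]. Let $\tilde T$ be the summand of $(\Sigma^\infty S_+)_{(\ell)}$ cut out by $1-\frac1p\sum\gamma$. Its motive $T$ is torsion, so by Lemma 6.2 some $\ell^a$ kills $\tilde T$. Thus $\tilde T$ is a retract of $(\Sigma^\infty S_+)/\ell^a$, and is compact and dualizable in $\mathrm{SH}(k)$.

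Put $\mathbb W=\tilde T\wedge(\Sigma^\infty\bar E_+)^\vee$. By Proposition 3.1(e), $R$ is cut out of $M_\ell\mathbb W=T\otimes M(\bar E)^\vee$ by a $\mathbb Z_\ell$-linear combination of maps induced by morphisms of varieties. Since $T$ is torsion, the coefficients can be taken to be integers. So this idempotent lies in the image of $\operatorname{End}(\mathbb W)$. By Lemma 6.2 it lifts to an idempotent of $\mathbb W$. Let $\tilde R$ be its image.

The inclusion $\bar E_0\subset S$ gives, by duality, a map $\mathbf 1\to\mathbb W$. Let $\tilde\eta$ be its projection to $\tilde R$. By Proposition 3.1(e), its motive is $\eta$.

The cone of $\mathbf 1\to\mathbb X_m\wedge\mathbb X_m^\vee$ is compact and vanishes after inverting $\ell$. So a power of $\ell$ kills it, and it is $\ell$-local. Its image under $M_\ell$ is zero by Proposition 6.1. By Lemma 6.2 its identity is nilpotent, so it is zero. ∎

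## 7. Proofs of Theorem A and Corollary B

Let $R_m\in\mathrm{DM}(k,\mathbb Z)$ be the motive of $\tilde R$. There is an exact triangle
$$X_m\to\mathbf 1\to R_m.$$
An object killed by a power of $\ell$ is unchanged by $\otimes\,\mathbb Z_\ell$. Likewise, the torsion idempotent defining $R$ is an integral correspondence. So $R_m$ is an integral Chow motive, namely $R$.

**Proof of Theorem A(1).** We may assume that $\kappa$ is algebraically closed. Fix a prime $\ell\ne p$ and an integer $\nu\ge1$.

Every perfect complex over $\mathbb Z_\ell$ is uniquely a finite sum of shifts of the modules $\mathbb Z_\ell$ and $\mathbb Z/\ell^a$. Define an invariant with values in $\mathbb Z[s^{\pm1}]$, additive on direct sums, by
$$\mathbb Z_\ell[j]\mapsto s^j,\qquad 
\mathbb Z/\ell^a[j]\mapsto\begin{cases}s^j(1+s)&\text{if }a\ge\nu,\\ 0&\text{if }a<\nu.\end{cases}$$
It is multiplicative, because $\mathbb Z/\ell^a\otimes^{\mathbf L}\mathbb Z/\ell^b\cong\mathbb Z/\ell^c\oplus\mathbb Z/\ell^c[1]$ with $c=\min(a,b)$.

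Composing with $r$ gives a ring homomorphism $\chi_{\ell,\nu}$ on the split Grothendieck ring of Chow motives over $\kappa$ with $\mathbb Z_\ell$-coefficients. By [Bo1, Theorem 5.3.1], this ring is the Grothendieck ring of the thick subcategory of $\mathrm{DM}(\kappa,\mathbb Z_\ell)$ that they generate.

For every prime power $m$ prime to $p$, the triangle above gives
$$\chi_{\ell,\nu}(X_m)=1-\chi_{\ell,\nu}(R_m)=\begin{cases}-s&\text{if }\ell^\nu\mid m,\\ 1&\text{otherwise.}\end{cases}\tag{7.1}$$

If $N$ is an invertible Chow motive, then $rN$ is a shift of $\mathbb Z_\ell$. So $\chi_{\ell,\nu}(N[j])$ does not depend on $\nu$.

Suppose that a finite product $\bigotimes_m X_m^{\otimes a_m}$ is isomorphic to such an $N[j]$. By (7.1), the sum $\sum_{n\ge\nu}a_{\ell^n}$ is independent of $\nu$. Hence every $a_{\ell^n}$ is zero. This holds for each $\ell$, which proves (1).

**Proof of (2).** The first assertion holds because a power of $\ell$ kills $\tilde R$. By (2.1), the map $\mathbf 1\to R_m$ is isomorphic in the étale category to the reduction map $\mathbf 1\to\mathbf 1/m$, whose fibre is $\mathbf 1$.

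**Proof of (3).** Torsion motives are numerically trivial, as observed in [V2]. Explicitly, the trace of an integral endomorphism of $(R_m)_\kappa$ is a torsion integer, hence zero. Every endomorphism modulo $\ell'$ lifts to an integral one. So $\Phi^\kappa_{\ell'}(R_m)=0$ and $\Phi^\kappa_{\ell'}(X_m)\cong\mathbf 1$.

On Chow motives, $\chi_{\ell,1}$ is the Poincaré polynomial of homology modulo $\ell$. It is therefore defined on $\mathrm{DM}_{gm}(k,\mathbb F_\ell)$. It takes the value $-s$ on $X_{\ell^n}$, so that object has infinite order. ∎

**Proof of Corollary B.** By continuity of $\mathrm{SH}$, each $\mathbb X_m$ comes from an invertible spectrum over a finite field $\mathbb F_{p^{d_m}}$. The norm functor to $\mathrm{SH}(\mathbb F_p)$ is symmetric monoidal and compatible with base change [BH]. It produces an invertible spectrum $\mathbb Y_m$ over $\mathbb F_p$, which over $k$ is a smash product of $d_m$ Galois conjugates of $\mathbb X_m$.

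Conjugation does not change the homology of $R_m$. So over any algebraically closed field of characteristic $p$, the invariant $\chi_{\ell,\nu}$ of the motive of $\mathbb Y_m$ is the $d_m$-th power of (7.1). The argument for (1) shows that these motives are linearly independent. The pull-backs of the $\mathbb Y_m$ to $\mathcal B$ generate the required subgroup. ∎
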